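\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage{hyperref}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Av}{\mathbf{E}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Gcal}{\mathcal{G}}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Kcal}{\mathcal{K}}
\newcommand{\Vcal}{\mathcal{V}}
\newcommand{\Pcal}{\mathcal{P}}
\newcommand{\Qop}{\mathcal{Q}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\ep}{\epsilon}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Prob}{\mathrm{Prob}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\norm}[1]{\lVert#1\rVert}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
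\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\title[Continuity of Lyapunov exponents over Markov chains]{Continuity of Lyapunov exponents over Markov chains with applications to mixed random-quasiperiodic cocycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which ergodic mixed random-quasiperiodic cocycles are continuity points of the Lyapunov spectrum. They are exactly those that satisfy exponential large deviations estimates from every initial phase. The fiber maps are merely continuous and of any dimension, and no irreducibility or arithmetic condition is imposed. If the frequency and the fiber map are drawn independently, continuity holds for all fiber laws if and only if the frequency law is mixing. The main tool is an effective stability theorem over an arbitrary stationary Markov chain. It also gives a short proof of the Avila--Eskin--Viana theorem and extends it to nonlinear volume preserving perturbations of random toral automorphisms.
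\end{abstract}

\maketitle

\section{Introduction and statements}\label{intro}

Let $A_1,A_2,\ldots$ be a stationary sequence of invertible $m\times m$ matrices, bounded together with their inverses. Its (mean) Lyapunov exponents $L_1\ge\cdots\ge L_m$ are defined by
\begin{equation}\label{def LE}
\Sigma_k:=L_1+\cdots+L_k=\lim_{n\to\infty}\frac1n\,\EE\log\norm{\wedge^k(A_n\cdots A_1)} .
\end{equation}
The limit is an infimum, so $\Sigma_k$ is an upper semicontinuous function of the data. Whether it is continuous depends on the nature of the process, and the two extreme cases behave in opposite ways.

For continuous cocycles over a deterministic base, such as a torus translation, discontinuity is common. A.~Furman~\cite{Furman} related it to non-uniform convergence in the multiplicative ergodic theorem. J.~Bochi~\cite{Bochi} and J.~Bochi, M.~Viana~\cite{BochiViana} proved that the continuity points are the cocycles whose Oseledets splitting is trivial or dominated.

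For i.i.d.\ matrices every compactly supported law is a continuity point. This was shown by H.~Furstenberg, Y.~Kifer~\cite{FK} under an irreducibility assumption, by C.~Bocker, M.~Viana~\cite{BockerViana} for $m=2$, and by A.~Avila, A.~Eskin, M.~Viana~\cite{AEV} in general. A simple top exponent is even pointwise H\"older continuous: see E.~Tall, M.~Viana~\cite{TV} for $m=2$ and P.~Barrientos~\cite{Barrientos}, who builds on~\cite{AEV}, for all $m$. Finite Markov shifts were treated for $m=2$ in~\cite{MV}.

Between these extremes lie the mixed random-quasiperiodic cocycles of A.~Cai, P.~Duarte and S.~Klein~\cite{CDK1}, which are i.i.d.\ compositions of quasiperiodic cocycles. The regularity of their exponents is the stated motivation for the study of the base dynamics in~\cite{CDK3}, the starting point of this paper. The known continuity results rest on genericity or non-degeneracy assumptions: see~\cite{BP,CDK2} for continuity, \cite{CDK4,LCZ} for local H\"older continuity, and~\cite{BNM} for quasi-irreducible random diffeomorphisms. They leave open where the border between the two behaviors lies. We locate it exactly.

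\medskip

Our first result is an abstract, effective stability theorem. Let $M$ be a Polish space and $m\ge2$. A \emph{Markov pair of cocycles} is a stationary sequence $\{(Z_k,A_k,B_k)\}_{k\in\Z}$ in $M\times\GL_m(\C)\times\GL_m(\C)$ such that, for each $k$, the terms of index $\le k$ and those of index $>k$ are conditionally independent given $Z_k$. One should think of $A_k$ and $B_k$ as attached to the transition from $Z_{k-1}$ to $Z_k$.

\begin{definition}\label{mean domination}
Let $\C^m=F\oplus E$ be an orthogonal splitting with $F\ne0$, and let $\gamma>0$. The cocycle $A$ is \emph{$\gamma$-dominated in the mean} if $A_1$ preserves $F$ and $E$ and if, almost surely, every unit vector $v\in F$ satisfies
\begin{equation}\label{D}
\EE\Big[\log\frac{\norm{A_1v}^2}{\norm{\wedge^2A_1}}\,\Big|\,Z_0\Big]\ge\gamma ,
\qquad
\EE\Big[\log\frac{\norm{A_1^*v}^2}{\norm{\wedge^2A_1}}\,\Big|\,Z_1\Big]\ge\gamma .
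\end{equation}
\end{definition}

\begin{theorem}\label{abstract}
Consider a Markov pair of cocycles with $\norm{A_k^{\pm1}}\le\Lambda$, $\norm{B_k^{\pm1}}\le\Lambda$ and $\norm{A_k-B_k}\le\ep$ almost surely. If $A$ is $\gamma$-dominated in the mean, then
$$|L_1(B)-L_1(A)|\le C\,\ep^\beta ,$$
where $C<\infty$ and $\beta>0$ depend only on $m$, $\Lambda$ and $\gamma$.
\end{theorem}

\begin{remark}
The chain need not be mixing, or even ergodic, and the constants do not depend on it. The perturbation is only measurable and need not preserve any subspace. Moreover, $E$ may be expanded more than $F$ over arbitrarily long stretches of time, so in general there is no invariant cone.
\end{remark}

We turn to mixed cocycles. Let $\Gcal=\T^d\times C^0(\T^d,\GL_m(\C))$ be the group of quasiperiodic cocycles. An element $g=(\alpha,A)$ has \emph{frequency} $\alpha$ and \emph{fiber map} $A=A_g$, and acts by $(\theta,v)\mapsto(\theta+\alpha,A(\theta)v)$. Let $\Prob_c(\Gcal)$ be the space of compactly supported laws on $\Gcal$. As in~\cite{AEV}, convergence in this space means weak convergence together with Hausdorff convergence of the supports.

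Given $\nu\in\Prob_c(\Gcal)$, draw $g_i=(\alpha_i,A_i)$ independently with law $\nu$ and put
$$A^n(\theta):=A_{g_n\cdots g_1}(\theta)=A_n(\theta+\alpha_1+\cdots+\alpha_{n-1})\cdots A_2(\theta+\alpha_1)\,A_1(\theta).$$
With $\theta$ uniformly distributed, \eqref{def LE} defines $\Sigma_k(\nu)$ and $L_k(\nu)$. An index $k$ with $L_k(\nu)>L_{k+1}(\nu)$ is a \emph{gap}, and $\wedge^k\nu$ denotes the law of $(\alpha_1,\wedge^kA_1)$. Let $\mu$ be the law of $\alpha_1$. Following~\cite{CDK1,CDK3}, we call $\mu$ and $\nu$ \emph{ergodic} if $\hat\mu(l)\neq1$ for all $l\in\Z^d\setminus\{0\}$, and we call $\mu$ \emph{mixing} if $|\hat\mu(l)|<1$ for all such $l$.

\begin{definition}
The \emph{equator} of $\nu$ is the family of subspaces
$$E_\theta:=\Big\{v\in\C^m\colon \limsup_{n\to\infty}\frac1n\log\norm{A^n(\theta)v}<L_1(\nu)\ \text{ almost surely}\Big\}.$$
We call it continuous if it agrees almost everywhere with a continuous subbundle.
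\end{definition}

The following is the main result. We write $s_1\ge s_2\ge\cdots$ for singular values.

\begin{theorem}\label{main}
For an ergodic $\nu\in\Prob_c(\Gcal)$, conditions \textup{(a)--(d)} below are equivalent.
\begin{enumerate}[\upshape(a)]
\item The functions $L_1,\ldots,L_m\colon\Prob_c(\Gcal)\to\R$ are continuous at $\nu$.
\item For \emph{every} $\theta\in\T^d$ and all $k$, $\frac1n\log s_k(A^n(\theta))\to L_k(\nu)$ almost surely.
\item For every $\kappa>0$ there are $C,c>0$ such that for all $\theta$, $k$ and $n$,
$$\Pp\Big\{\Big|\frac1n\log s_k(A^n(\theta))-L_k(\nu)\Big|>\kappa\Big\}\le Ce^{-cn}.$$
\item For every gap $k$, the equator of $\wedge^k\nu$ is continuous.
\end{enumerate}
If they hold, there are $C,\beta>0$ with the following property. Let $\delta>0$ be small, and suppose that $\tilde\nu$ can be coupled with $\nu$ so that the frequencies agree and the fiber maps are uniformly $\delta$-close. Then $|\Sigma_k(\tilde\nu)-\Sigma_k(\nu)|\le C\delta^\beta$ at every gap $k$.
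\end{theorem}

\begin{remark}
If the fiber maps are constant, (b) is the Furstenberg--Kesten theorem, and we recover the theorem of~\cite{AEV}, which our proof does not use. If $\nu$ is a Dirac mass, (d) says that the Oseledets splitting is trivial or dominated, which is the criterion of~\cite{BochiViana}. In that work, unlike here, the base is kept fixed. Quasi-irreducibility is the case in which the equator is zero.
\end{remark}

\begin{remark}
The abstract continuity theorem of~\cite{DK} requires large deviations estimates that hold uniformly near the given cocycle. Condition (c) involves the single law $\nu$, and it turns out to be necessary as well as sufficient.
\end{remark}

\begin{remark}
When (b)--(d) fail, the exponents drop along ergodic laws whose fiber maps have the form $A\circ\varphi$, where $A$ is a fiber map in $\supp\nu$ and $\varphi$ is close to the identity of $\T^d$. The theorem is therefore also valid within the classes of real, symplectic or Schr\"odinger cocycles.
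\end{remark}

In~\cite{CDK3} the mixing condition on $\mu$ is used to obtain large deviations in the base. It is also the exact condition under which a random frequency removes all discontinuities in the fiber.

\begin{theorem}\label{mixing thm}
For an ergodic $\mu\in\Prob(\T^d)$, conditions \textup{(i)--(iii)} below are equivalent.
\begin{enumerate}[\upshape(i)]
\item The measure $\mu$ is mixing.
\item For every $m$ and every compactly supported law $\pi$ on $C^0(\T^d,\GL_m(\C))$, the law $\mu\times\pi$ satisfies \textup{(a)--(d)}.
\item The map $A\mapsto L_1(\mu\times\delta_A)$ is continuous on $C^0(\T^d,\SL_2(\R))$.
\end{enumerate}
\end{theorem}

For example, consider a Schr\"odinger operator on the line or on a strip with potential $v(\theta+\alpha_1+\cdots+\alpha_n)$, where $v$ is continuous and $\mu$ is mixing. Two suitably chosen frequencies suffice for this. Then all its exponents are jointly continuous in the energy, $v$ and $\mu$.

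Finally, since Theorem~\ref{abstract} is uniform over all chains, it also applies to nonlinear perturbations.

\begin{theorem}\label{nonlinear}
Let $\pi$ be a compactly supported law on $\GL_m(\C)$ and let $\kappa>0$. There is $\delta>0$ with the following property. Let $(A_i,f_i,B_i)$ be i.i.d., where $A_i$ has law $\pi$, $f_i$ is an invertible measure preserving map of a standard probability space $M$, and $B_i\colon M\to\GL_m(\C)$ satisfies $\sup_x\norm{B_i(x)-A_i}\le\delta$, everything being jointly measurable. Then the mean exponents of the products $B_n(f_{n-1}\cdots f_1x)\cdots B_1(x)$ are within $\kappa$ of those of $\pi$.

In particular, for any finite family of toral automorphisms composed at random, the integrated Lyapunov exponents are continuous under $C^1$-small volume preserving perturbations.
\end{theorem}

Section~\ref{markov} contains the proof of Theorem~\ref{abstract}. In Section~\ref{factors} we split the part of a mixed cocycle that carries a simple top exponent into a random and a deterministic tensor factor. In Section~\ref{mixed} we show that continuity holds exactly when the deterministic factor is trivial, and we deduce the remaining theorems.

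\section{Stability of the exponent for Markov processes}\label{markov}

The exponent can drop only if the direction coming from the past is often extremely close to the slow hyperplane of the future. These two objects are independent given the present state, so the conditional law of the direction must then concentrate near a proper subspace. We bound this concentration by a logarithmic energy, and then pass to the exponent through a variational problem for Hermitian forms. The idea of using energies on Grassmannians comes from~\cite{AEV}, although the energy and the way it is estimated are different here.

In this section $C$, $c$ and $K$ denote positive constants that depend only on $m,\Lambda,\gamma$, with $K$ an integer. We may assume that $\ep$ is small. Write $\Pp_k$ and $\EE_k$ for probability and expectation conditioned on $Z_k$, and $w=w_F+w_E$ for the components of a vector. For $k\le l$ let $A_{k,l}:=A_l\cdots A_{k+1}$ and $A_{l,k}:=A_{k,l}^{-1}$, and likewise for $B$. When $k$ and $n$ are understood, put
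$$X:=A_{k,k+n},\qquad Y:=B_{k,k+n},\qquad r_n:=e^{-\gamma n/8}.$$
Call $n$ \emph{admissible} if $n_0\le n\le c_0\log(1/\ep)$. Here $n_0$ is a large constant, and $c_0$ is a small constant that will be decreased finitely many times. Since $\norm{X-Y}\le n\Lambda^n\ep$, for admissible $n$ we may assume that $\norm{X-Y}\le e^{-Cn}$ with any prescribed $C$.

\subsection{Large deviations and the upper bound}

\begin{lemma}\label{ldt}
Each of the following holds with $\Pp_k$-probability at least $1-e^{-cn}$.
\begin{enumerate}[\upshape(1)]
\item For $n\ge1$ and a given unit vector $v\in F$,
$$\norm{\wedge^2X}\le r_n^4\norm{Xv}^2\quad\text{and}\quad\norm{X|_E}\le r_n^4\norm{Xv}.$$
\item For admissible $n$ and a given unit vector $w$ with $\norm{w_F}\ge r_n/4$,
$$\norm{Yw}^2>4\norm{\wedge^2Y}\quad\text{and}\quad\norm{(Yw)_E}\le r_n\norm{(Yw)_F}.$$
\end{enumerate}
The same statements hold for $X^*$ and $Y^*$ with respect to $\Pp_{k+n}$.
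\end{lemma}

\begin{proof}
By the Markov property and~\eqref{D}, $\log(\norm{Xv}^2/\norm{\wedge^2X})$ is bounded below by a sum of $n$ bounded terms, each of conditional mean at least $\gamma$ given the preceding steps. Azuma's inequality gives the first bound in (1). The second follows because $Xv\perp XE$, so that $\norm{Xv}\norm{X|_E}\le\norm{\wedge^2X}$.

For $v=w_F/\norm{w_F}$, item (1) gives $\norm{\wedge^2X}\le16r_n^2\norm{Xw_F}^2$ and $\norm{Xw_E}\le4r_n^3\norm{Xw_F}$. This implies (2), as $\norm{X-Y}\le e^{-Cn}$. For the adjoints, reverse time and use the second half of~\eqref{D}.
\end{proof}

For $k\ge0$ and $u\in\C^m$ define $H_k(u):=\EE_k\log\norm{A_{0,k}^*u_F}$, a function of $Z_k$ and $u$. Let $h_k$ be its maximum on the unit sphere of $F$. By the Markov property,
\begin{equation}\label{H mart}
\EE_{k+n}\,H_k(X^*u)=H_{k+n}(u).
\end{equation}

\begin{lemma}\label{H lemma}
We have $H_k(u)=h_k+\log\norm{u_F}+O(1)$ and $\frac1k\EE h_k\to L_1(A)$. If $n$ is admissible and $\norm{u_F}\ge r_n\norm{u}>0$, then $|H_k(Y^*u)-H_k(X^*u)|\le e^{-n}$.
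\end{lemma}

\begin{proof}
For unit vectors $v,v'\in F$ let $\delta_i$ be the sine of the angle between $A_{k-i,k}^*v$ and $A_{k-i,k}^*v'$. Telescoping gives $|H_k(v)-H_k(v')|\le C\sum_{i<k}\EE_k\delta_i$. We always have $\delta_i\le\Lambda^{4i}\delta_0$, and $\EE_k\delta_i\le Ce^{-ci}$ by Lemma~\ref{ldt}(1). Hence $|H_k(v)-H_k(v')|\le C\delta_0^{\,c}$, which gives the first and third claims.

Averaging over $v$ shows that $h_k=\EE_k\log\norm{A_{0,k}|_F}+O(1)$. Since $\norm{A_{0,k}|_F}=\norm{A_{0,k}}$ with probability at least $1-e^{-ck}$, the second claim follows.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{abstract}]
Let $n$ be the largest admissible integer and put
$$U_k(u):=\max\{H_k(u),\,h_k+\log\norm{u_E}\}=h_k+\log\norm{u}+O(1).$$
We claim that $\EE_{k+n}U_k(Y^*u)\le U_{k+n}(u)+Cne^{-cn}$. We may take $\norm u=1$.

If $\norm{u_F}\ge r_n$, then by Lemmas~\ref{ldt}(2) and~\ref{H lemma} we have $U_k(Y^*u)=H_k(Y^*u)\le H_k(X^*u)+e^{-n}$ with probability at least $1-e^{-cn}$. In any case $U_k(Y^*u)\le H_k(X^*u)+Cn$, and the claim follows from~\eqref{H mart}.

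If $\norm{u_F}<r_n$, write $u_F$ as a multiple of a unit vector $v\in F$. By Lemma~\ref{ldt}(1), $\norm{Y^*u}\le2r_n\norm{X^*v}$ with probability at least $1-e^{-cn}$. Therefore $\EE_{k+n}U_k(Y^*u)\le H_{k+n}(v)+\log r_n+C\le U_{k+n}(u)$.

Iterating the claim, $\EE\log\norm{B_{0,N}^*u}\le\EE h_N+C+CNe^{-cn}$ for all multiples $N$ of $n$. Average over $u$ and let $N\to\infty$ to get $L_1(B)\le L_1(A)+Ce^{-cn}$. The last term is at most $C\ep^\beta$.
\end{proof}

\subsection{An energy estimate}

Fix $1\le j<m$. On the Grassmannian $\Gr_j$ of $j$-planes in $\C^m$ we use the distance $\operatorname{dist}(W,W')=\norm{P_W-P_{W'}}$, where $P_W$ is the orthogonal projection. It is the sine of the largest principal angle. If $w,w'\in\wedge^j\C^m$ are unit vectors representing $W,W'$, put
$$\Kcal(W,W'):=-\frac12\log\big(1-|\langle w,w'\rangle|^2\big)=\sum_{l\ge1}\frac{|\langle w,w'\rangle|^{2l}}{2l}.$$
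This kernel is nonnegative and positive definite, and $0\le\log\frac1{\operatorname{dist}}-\Kcal\le C$. For signed measures with bounded densities let
$$I(\sigma,\sigma'):=\iint\Kcal\,d\sigma\,d\sigma',\qquad I(\sigma):=I(\sigma,\sigma),\qquad \Phi_\sigma(W):=\int\Kcal(W,\cdot)\,d\sigma .$$
We use three facts. In the last two, $\sigma$ and $\sigma'$ are positive and have mass at most one.
\begin{enumerate}
\item[(E1)] $|\Kcal(YW,YW')-\Kcal(W,W')|\le Cn$, since $Y$ is $e^{Cn}$-bi-Lipschitz on $\Gr_j$.
\item[(E2)] If $\sigma$ and $\sigma'$ are carried by sets at distance at least $\delta$, then $I(\sigma,\sigma')\le\log(1/\delta)$.
\item[(E3)] $2I(\sigma',Y\sigma)\le\lambda I(\sigma')+\lambda^{-1}I(\sigma)+Cn$ for every $\lambda>0$.
\end{enumerate}
For $\lambda\ge1$, (E3) follows from the Cauchy--Schwarz inequality and (E1). For $\lambda<1$, first replace $I(\sigma',Y\sigma)$ by $I(Y^{-1}\sigma',\sigma)$.

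Let $\eta$ be a probability measure with bounded density on the projective space, whose points we represent by unit vectors. Denote by $\eta^{[j]}$ the law of the span of $j$ independent samples $x_1,\ldots,x_j$ of $\eta$, and put
$$\Vcal(\eta):=\int\log\norm{x_1\wedge\cdots\wedge x_j}\,d\eta^{\otimes j}\le0 .$$
The map $\eta\mapsto\eta^{[j]}$ is not linear, so it does not preserve stationarity. The next lemma shows that a single concave functional accounts for the error. For the principle of checking convexity two variables at a time, see~\cite{Bilyk}.

\begin{lemma}\label{concave}
The functional $\Vcal$ is concave. For every $W\in\Gr_j$ there is a concave functional $\Vcal_W$ such that
$$\big|\Phi_{\eta^{[j]}}(W)-\Vcal(\eta)+\Vcal_W(\eta)\big|\le C\quad\text{for all }\eta .$$
\end{lemma}

\begin{proof}
For linearly independent vectors $\zeta_1,\ldots,\zeta_j$ let
$$\Vcal^\zeta(\eta):=\int\log\big|\det(\langle x_l,\zeta_i\rangle)_{i,l}\big|\,d\eta^{\otimes j}.$$
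We first show that $\Vcal^\zeta$ is concave. For $j=1$ it is linear. For $j\ge2$ and generic fixed $x_3,\ldots,x_j$, the determinant equals $\det(px_1,px_2)$ for a surjective linear map $p\colon\C^m\to\C^2$. The logarithm of its modulus is
$$\log\norm{px_1}+\log\norm{px_2}-\Kcal(\C px_1,\C px_2),$$
where $\Kcal$ is the kernel on the lines of $\C^2$. If $\chi$ is a signed measure of total mass zero, the integral of this expression against $\chi\otimes\chi$ is therefore nonpositive. Integrating over $x_3,\ldots,x_j$, we see that the second derivative of $\Vcal^\zeta$ in the direction $\chi$ is nonpositive.

Now let $\zeta_2,\ldots,\zeta_j$ be independent standard Gaussian vectors in $\C^m$. If $W'$ is the span of the $x_l$, the average of $\log|\det|$ over these vectors is
$$\log\norm{x_1\wedge\cdots\wedge x_j}+\log\norm{P_{W'}\zeta_1}+\mathrm{const}.$$
Averaging also over a standard Gaussian $\zeta_1\in\C^m$ shows that $\Vcal$ is, up to a constant, an average of the $\Vcal^\zeta$. Define $\Vcal_W$ by averaging instead over a standard Gaussian $\zeta_1\in W^\perp$. In that case the mean of $\log\norm{P_{W'}\zeta_1}$ is $\log\norm{P_{W'}P_{W^\perp}}+O(1)=-\Kcal(W,W')+O(1)$.
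\end{proof}

Let $\xi_0$ be uniform on the unit sphere and independent of the process, and let $\xi_k:=B_{0,k}\xi_0$. Fix a large $N$. For $0\le k<N$ let $\eta_k$ be the conditional law of the direction of $\xi_k$ given $Z_k$. Extend this definition to all $k\in\Z$ by restarting from the uniform law at each multiple of $N$. The densities of the $\eta_k$ are bounded in terms of $N$, and
\begin{equation}\label{eta}
\eta_k=\EE_k[B_k\eta_{k-1}]\qquad\text{for }k\notin N\Z .
\end{equation}
Put $\rho_k:=\eta_k^{[j]}$. Let $\Av$ denote expectation followed by the average over $0\le k<N$. By stationarity, $\Av$ is unaffected by a shift of the index $k$. The \emph{energy} of a Borel set $S\subset\Gr_j$ is
$$\En(S):=\Av\, I(\ind_S\rho_k,\rho_k)<\infty .$$
It is additive in $S$, and it dominates $\Av\,I(\ind_S\rho_k)$.

For a subspace $W$ of any dimension define
$$s(W):=\norm{P_FP_W},\qquad t(W):=\norm{P_FP_{W^\perp}} .$$
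Thus $s(W)$ is small when $W$ nearly lies in $E$, and $t(W)$ is small when $W$ nearly contains $F$. Both functions are $1$-Lipschitz and $s^2+t^2\ge1$. Since $A_k$ preserves the splitting,
\begin{equation}\label{slow}
s(B_k^{\pm1}W)\le\Lambda^3(s(W)+\ep),\qquad t(B_k^{\pm1}W)\le\Lambda^3(t(W)+\ep).
\end{equation}
The total energy need not stay bounded as $N\to\infty$. What we can control is the energy of the transitional zone
$$T_n:=\{W\colon s(W)\ge r_n,\ t(W)\ge r_n\}.$$

\begin{proposition}\label{energy}
For admissible $n$ we have $\En(T_n)\le Cn^2$, uniformly in $N$.
\end{proposition}

\begin{proof}
Write $\rho=\rho_k$ and $\rho'=\rho_{k+n}$.

\smallskip
\emph{Step 1: approximate stationarity.}
For $k\notin N\Z$ let $d_k:=\Vcal(\eta_k)-\EE_k\Vcal(B_k\eta_{k-1})$, and let $d_k:=0$ otherwise. By~\eqref{eta} and concavity, $d_k\ge0$. Since $|\Vcal(B_k\eta)-\Vcal(\eta)|\le C$ and $\Vcal\le0$, telescoping gives $\Av\,d_k\le C$. Lemma~\ref{concave}, Jensen's inequality for $\Vcal_W$ and (E1) yield
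$$\Phi_{\rho_k}(W)\le\EE_k\,\Phi_{\rho_{k-1}}(B_k^{-1}W)+d_k+C\qquad\text{for all }W .$$
This also holds for $k\in N\Z$, where the left side is bounded. Iterate $n$ times using the Markov property, and integrate against $\ind_U\rho'$. For every Borel set $U$ and every $n\ge1$ we get
\begin{equation}\label{sub}
\En(U)\le\Av\,I(\ind_U\rho',Y\rho)+Cn .
\end{equation}
Taking $U=\Gr_j$, expanding the square and using (E1), we obtain
\begin{equation}\label{almost inv}
\Av\,I(\rho_{k+i}-B_{k,k+i}\rho_k)\le C|i| ,
\end{equation}
first for $i\ge0$ and then, by (E1) again, for all $i\in\Z$.

\smallskip
\emph{Step 2: the energy grows at most polynomially.} We claim that
\begin{equation}\label{poly}
\En(T_n)\le Cn\,\En(T_{n_0})+Cn^2 .
\end{equation}
Let $r_*:=1/(8\Lambda^3)$ and $T_*:=\{s\ge r_*,\,t\ge r_*\}$. We may assume that $\ep\le r_*$ and $r_{n_0}\le r_*/2$.

Take $W\in T_n$. If $s(W)<r_*$, Lemma~\ref{ldt}(2) gives $s(B_{k,k+n}W)\ge1/2$ with $\Pp_k$-probability at least $1/2$. At the first $i$ with $s(B_{k,k+i}W)\ge r_*$, this value is at most $1/4$ by~\eqref{slow}, so that $B_{k,k+i}W\in T_*$. If $t(W)<r_*$, the same argument applies backwards in time, because $(B_{k,k-n}W)^\perp=B_{k-n,k}^*W^\perp$. In all cases, then, with $\Pp_k$-probability at least $1/2$ there is $|i|\le n$ such that $B_{k,k+i}W\in T_*$.

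Since $\rho_k$ is a function of $Z_k$, it follows from Fubini's theorem and (E1) that
$$\En(T_n)\le2\sum_{|i|\le n}\Av\,y_i+Cn^2,\qquad y_i:=I(\ind_{T_*}\sigma_i,\sigma_i),\quad\sigma_i:=B_{k,k+i}\rho_k .$$
By Cauchy--Schwarz, (E2) and the bound $I(\ind_{T_*}\sigma_i)\le y_i$,
$$y_i\le\sqrt{y_i}\,\Big(I(\sigma_i-\rho_{k+i})^{1/2}+I(\ind_{T_{n_0}}\rho_{k+i})^{1/2}\Big)+C .$$
Together with~\eqref{almost inv}, this gives $\Av\,y_i\le2\En(T_{n_0})+Cn$, and~\eqref{poly} follows.

\smallskip
\emph{Step 3: a large energy would grow exponentially.} We claim that
\begin{equation}\label{expo}
\En(T_n)\le Ce^{-cn}\,\En(T_{Kn})+Cn .
\end{equation}
Let $U:=\{t\ge r_n\}$ and $U_0:=\{s<r_n\}$, so that $U$ is the disjoint union of $U_0$ and $T_n$. Consider the random set
$$S:=\{W\colon s(W)\ge r_n,\ t(YW)\ge r_n/2\}.$$
If $W\notin U_0\cup S$, then $YW$ is at distance at least $r_n/2$ from $U$. So~\eqref{sub}, (E2) and (E3) with $\lambda=1$ give
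$$\En(U)\le\tfrac12\En(U)+\tfrac12\En(U_0)+\Av\,I(\rho',Y(\ind_S\rho))+Cn ,$$
that is,
\begin{equation}\label{flux}
\En(T_n)\le2\,\Av\,I(\rho',Y(\ind_S\rho))+Cn .
\end{equation}

Next we show that every $W\in S$ is atypical in one of the two directions of time. Take unit vectors $w\in W$ and $u\perp YW$, and let $u'=Yw/\norm{Yw}$ and $w'=Y^*u/\norm{Y^*u}$. Then
$$\norm{Yw}\,\norm{Y^*u}=|\langle Yw\wedge Yw',\,u'\wedge u\rangle|\le\norm{\wedge^2Y}.$$
Hence $S=S_1\cup S_2$, where
\begin{align*}
S_1&:=\{W\in S\colon\norm{Y|_W}^2\le\norm{\wedge^2Y}\},\\
S_2&:=\{W\in S\colon\norm{Y^*|_{(YW)^\perp}}^2\le\norm{\wedge^2Y}\}.
\end{align*}
Let $S_2'$ be the $r_{Kn}$-neighborhood of $YS_2$. If $K$ is large, then by~\eqref{slow} the $r_{Kn}$-neighborhoods of $S$ and $YS$ lie in $T_{Kn}$. Moreover, each $W'\in S_2'$ satisfies $t(W')\ge r_n/4$ and $\norm{Y^*|_{W'^\perp}}^2\le4\norm{\wedge^2Y}$. By Lemma~\ref{ldt}(2), for fixed $W$ and $W'$,
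$$\Pp_k\{W\in S_1\}\le e^{-cn},\qquad\Pp_{k+n}\{W'\in S_2'\}\le e^{-cn}.$$
Since $\rho$ is a function of $Z_k$ and $\rho'$ is a function of $Z_{k+n}$,
$$\Av\,I(\ind_{S_1}\rho)\le e^{-cn}\En(T_{Kn}),\qquad\Av\,I(\ind_{S_2'}\rho')\le e^{-cn}\En(T_{Kn}).$$
On the other hand, by (E2),
$$I(\rho',Y(\ind_S\rho))\le I(\ind_{T_{Kn}}\rho',Y(\ind_{S_1}\rho))+I(\ind_{S_2'}\rho',Y(\ind_{T_{Kn}}\rho))+Cn .$$
Apply (E3) to these two terms, with $\lambda=e^{-cn/2}$ and $\lambda=e^{cn/2}$ respectively. Inserting the result in~\eqref{flux} proves~\eqref{expo}.

\smallskip
Finally, combine~\eqref{expo} with~\eqref{poly} at the scale $Kn$. For a large constant $n$ we get $\En(T_{n_0})\le\En(T_n)\le\frac12\En(T_{n_0})+C$. Thus $\En(T_{n_0})\le C$, and~\eqref{poly} concludes the proof.
\end{proof}

\subsection{Extremal forms and the lower bound}

Let $n$ be the largest integer such that $2Kn$ is admissible, where $K$ is a large constant. Let $0<\tau<1/(2m)$. For $k\ge0$ and a positive definite Hermitian matrix $Q$ define
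\begin{align*}
\psi_k(Q)&:=\max\{H_k(u)\colon\norm{u_E}\le\norm{u_F},\ uu^*\le Q\},\\
J_k(Q)&:=\EE_k\log\norm{Q^{1/2}\xi_k}-\frac\tau2\log\det Q-(1-m\tau)\,\psi_k(Q).
\end{align*}
The function $J_k$ is a variant of the one that defines Tyler's scatter matrix~\cite{Tyler}. It is continuous and invariant under scaling of $Q$. On $\{\norm Q=1\}$ its first and third terms are bounded below, because $\eta_k$ has bounded density. Hence it attains its minimum $G_k$, at a matrix $Q_k$ that we choose as a measurable function of $Z_k$.

Let $q_1^2\le\cdots\le q_m^2$ be the eigenvalues of $Q_k$, and let $W_j$ be the span of the first $j$ vectors of a corresponding orthonormal eigenbasis. Define the \emph{defect}
$$D_k:=\sum_{1\le j<m,\ W_j\in T_{Kn}}\log(q_{j+1}/q_j).$$

\begin{lemma}\label{defect}
For every $N$ we have $\frac1N\sum_{k=0}^{N-1}\EE D_k\le C\tau^{-2m}n^2$.
\end{lemma}

\begin{proof}
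Let $Q=Q_k$ and write $\bar x:=Q^{1/2}x/\norm{Q^{1/2}x}$. Since $\psi_k$ is increasing in $Q$, the sum of the first two terms of $J_k$ cannot decrease when a positive semidefinite matrix is added to $Q$. Differentiating, we get
$$\int\bar x\,\bar x^*\,d\eta_k(x)\ge\tau\,\mathrm{Id}.$$
Let $x_1,\ldots,x_j$ be independent samples of $\eta_k$. The quantity $\norm{P_{W_j}\bar x_1\wedge\cdots\wedge P_{W_j}\bar x_j}^2$ is at most $1$. Its mean is $j!$ times the determinant of the compression of the above matrix to $W_j$, so it is at least $\tau^m$. Hence this quantity is at least $\tau^m/2$ with probability at least $\tau^m/2$.

In that event the span of the $\bar x_i$ is the graph of a map $W_j\to W_j^\perp$ of norm at most $2\tau^{-m}$. Applying $Q^{-1/2}$, the span of the $x_i$ is the graph of a map of norm at most $\delta:=2\tau^{-m}q_j/q_{j+1}$. Thus $\eta_k^{[j]}$ gives mass at least $\tau^m/2$ to the ball of radius $\delta$ about $W_j$.

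If $W_j\in T_{Kn}$, then either $\delta>r_{Kn}/2$ or this ball lies in $T_{2Kn}$. In both cases
$$\log(q_{j+1}/q_j)\le Cn+C\log(1/\tau)+4\tau^{-2m}\,I\big(\ind_{T_{2Kn}}\eta_k^{[j]}\big).$$
Sum over $j$ and apply Proposition~\ref{energy}.
\end{proof}

\begin{lemma}\label{drift}
For $k\ge0$ we have $\EE G_{k+n}\ge\EE G_k-C\tau n-e^{-cn}(\EE D_{k+n}+Cn)$.
\end{lemma}

\begin{proof}
Let $Q=Q_{k+n}$, with $q_j$ and $W_j$ as above, and let $u$ realize $\psi_{k+n}(Q)$. Let $a\ge0$ be the largest index with $s(W_a)<r_{Kn}$, and let $b\le m$ be the smallest index with $t(W_b)<r_{Kn}$. Along the flag $s$ increases and $t$ decreases. Hence $a<b$ and $D_{k+n}=\log(q_b/q_{a+1})$.

With $v:=u_F/\norm{u_F}$ we have
$$q_b\ge\norm{P_{W_b}u}\ge|\langle u,P_{W_b}v\rangle|\ge\norm{u_F}-r_{Kn}\norm u\ge\norm u/2 .$$
Let $u'$ be the multiple of $P_{W_a^\perp}v$ of norm $q_{a+1}$. Then $u'u'^*\le Q$ and $\norm{u'_E}\le2r_{Kn}\norm{u'}$. Since $K$ is large, $Y^*u'$ is \emph{always} a competitor in the definition of $\psi_k(Y^*QY)$. By Lemma~\ref{H lemma},
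$$\psi_k(Y^*QY)\ge H_k(Y^*u')\ge H_k(X^*u)-D_{k+n}-Cn .$$
By Lemma~\ref{ldt}(2), with $\Pp_{k+n}$-probability at least $1-e^{-cn}$ the vector $Y^*u$ is a competitor too, and then $\psi_k(Y^*QY)\ge H_k(X^*u)-e^{-n}$. In view of~\eqref{H mart},
$$\EE_{k+n}\,\psi_k(Y^*QY)\ge\psi_{k+n}(Q)-e^{-cn}(D_{k+n}+Cn).$$
Finally, $\xi_k$ is independent of $(Y,Z_{k+n})$ given $Z_k$, so
\begin{align*}
J_{k+n}(Q)={}&\EE_{k+n}\big[J_k(Y^*QY)+\tau\log|\det Y|\big]\\
&+(1-m\tau)\big(\EE_{k+n}\,\psi_k(Y^*QY)-\psi_{k+n}(Q)\big).
\end{align*}
As $J_k(Y^*QY)\ge G_k$, the lemma follows.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{abstract}]
We have
$$\EE G_k\le\EE J_k(\mathrm{Id})\le\EE\log\norm{B_{0,k}}-(1-m\tau)\,\EE h_k .$$
Sum the inequality of Lemma~\ref{drift} over $0\le k<N-n$, divide by $nN$ and let $N\to\infty$. By Lemmas~\ref{H lemma} and~\ref{defect},
$$L_1(B)-(1-m\tau)L_1(A)\ge-C\tau-Cne^{-cn}\tau^{-2m}.$$
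Take $\tau=e^{-cn/(4m)}$. Since $n$ is comparable to $\log(1/\ep)$, we conclude that $L_1(B)\ge L_1(A)-C\ep^\beta$.
\end{proof}

\section{Leading factors}\label{factors}

Fix an ergodic $\nu\in\Prob_c(\Gcal)$, and let $\Gamma$ be the group generated by $\supp\nu$. Let $\Qop\phi(\theta):=\int\phi(\theta+\alpha)\,d\mu(\alpha)$. By Fourier series (see also~\cite{CDK1}), the Ces\`aro averages of $\Qop^n\phi$ converge uniformly to $\int\phi$ for every continuous $\phi$. Hence the Haar measure is the only stationary measure, and $\supp\mu$ generates a dense semigroup. In particular:
\begin{equation}\label{minimal}
\text{\emph{a semicontinuous $\Gamma$-invariant function $\T^d\to\Z$ is constant.}}
\end{equation}

The equator is a proper measurable subbundle. For $\nu$-a.e.\ $(\alpha,A)$ it satisfies $A(\theta)E_\theta\subset E_{\theta+\alpha}$, with equality for a.e.\ $\theta$ because translations preserve the measure. Since $\Gcal$ acts continuously on measurable subbundles for the convergence in measure, the equator is invariant, almost everywhere, under each element of $\Gamma$.

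We first recall the uniform upper large deviations estimate, which for norms of cocycles goes back to~\cite{CDK1}.

\begin{lemma}\label{upper}
Let $\phi\colon\Gamma\times\T^d\to\R$ be continuous and subadditive, meaning that $\phi(g'g,\theta)\le\phi(g',\theta+\alpha)+\phi(g,\theta)$ when $g$ has frequency $\alpha$. Put $\phi_n(\theta):=\phi(g_n\cdots g_1,\theta)$ and suppose that $\lambda:=\lim\frac1n\int\EE\phi_n$ is finite. For every $\kappa>0$ and every large $n_1$ there are $C,c>0$ such that
$$\sup_\theta\EE\phi_{n_1}(\theta)<n_1(\lambda+\kappa/2),\qquad\sup_\theta\Pp\{\phi_n(\theta)>n(\lambda+\kappa)\}\le Ce^{-cn}$$
for all $n$. The same bounds hold for all laws on $\supp\nu$ that are weakly close to $\nu$.
\end{lemma}

\begin{proof}
The functions $u_n=\EE\phi_n$ satisfy $u_{n+l}\le u_n+\Qop^nu_l$. Hence $u_n\le\frac1l\sum_{i<n}\Qop^iu_l+C_l$ for each $l$, which gives the first bound. This bound is an open condition on the law. It implies the second one by Azuma's inequality applied to blocks of length $n_1$.
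\end{proof}

For the rest of this section assume that $L_1>L_2$. Take a maximal flag of continuous $\Gamma$-invariant subbundles of $\T^d\times\C^m$, and call its successive quotients \emph{factors}. A factor has no nontrivial continuous invariant subbundle. The Lyapunov spectrum is the union of the spectra of the factors, so exactly one of them has $L_1$ as an exponent. We call it a \emph{leading factor} of $\nu$ and denote it by $V$.

\begin{proposition}\label{tensor}
There are integers $a,b\ge1$ and local continuous identifications $V_\theta\simeq\C^a\otimes\C^b$, differing by tensor products of unitary maps, with the following properties.
\begin{enumerate}[\upshape(1)]
\item Each $g\in\Gamma$ acts on $V$ as $A'_g(\theta)\otimes A''_g(\theta)$, where $|\det A''_g|=1$.
\item Up to a scalar of modulus one, $A''_g(\theta)$ depends only on $\theta$ and on the frequency of $g$.
\item Every measurable $\Gamma$-invariant subbundle of $V$ has the form $\C^a\otimes H_\theta$.
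\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Gamma_0\subset\Gamma$ be the normal subgroup of elements of frequency zero. Let $\Acal_\theta\subset\operatorname{End}(V_\theta)$ be the algebra spanned by their actions. An element of frequency $\alpha$ conjugates $\Acal_\theta$ onto $\Acal_{\theta+\alpha}$. By~\eqref{minimal}, $\dim\Acal_\theta$ is constant, so $\Acal$ is a continuous bundle of algebras.

In the same way, its center, its radical $\mathcal R_\theta$ (the kernel of the trace form) and the subspaces $\mathcal R_\theta V_\theta$ form continuous invariant bundles. Since $\mathcal R_\theta$ is nilpotent, $\mathcal R_\theta V_\theta\ne V_\theta$, so this subbundle vanishes. Thus $\Acal_\theta$ is semisimple.

The minimal central idempotents of the algebras $\Acal_\theta$ form a finite covering of $\T^d$. The group $\Gamma$ acts on it by lifts of translations, hence by isometries. By~\eqref{minimal}, a nonempty closed invariant subset is a subcovering, and so it defines a continuous invariant subbundle of $V$. Therefore the action is minimal and, being isometric, ergodic for the lifted Haar measure. The isotypic components of $V_\theta$ form a cocycle over this covering, so almost all of them have the same top exponent. Since $L_1$ is simple, the covering has one sheet.

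Thus $\Acal_\theta$ is isomorphic to the algebra of $a\times a$ matrices. Local continuous matrix units identify $V_\theta$ with $\C^a\otimes\C^b$, with $\Acal_\theta$ acting on the first factor. The structure group $\GL_a\otimes\GL_b$ reduces, as usual, to its maximal compact subgroup. Now (1) is the Skolem--Noether theorem. Item (2) holds because $\Gamma_0$ acts on the first factor only. For (3), note that a countable subset of $\Gamma_0$ spans all the $\Acal_\theta$, so an invariant subbundle is almost everywhere an $\Acal_\theta$-submodule.
\end{proof}

We call $b$ the \emph{multiplicity} of $V$. Let $L_i'$ and $L_i''$ be the exponents of $A'$ and $A''$. The exponents of $V$ are their pairwise sums, so
\begin{equation}\label{sums}
L_1'+L_1''=L_1,\qquad\text{and}\qquad L_1'+L_2''\le L_2\quad\text{if }b\ge2 .
\end{equation}

\begin{proposition}\label{uniform growth}
Suppose that $b=1$, and let $A_V^n$ be the cocycle induced on $V$. Then, uniformly in $\theta$ and in unit vectors $v\in V_\theta$,
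$$\frac1n\EE\log\norm{A_V^n(\theta)v}\to L_1,\qquad\frac1n\EE\log\norm{A_V^n(\theta-\alpha_1-\cdots-\alpha_n)^*v}\to L_1 .$$
\end{proposition}

\begin{proof}
We follow the argument of~\cite{FK}; see also~\cite{CDK2}. The upper bound is Lemma~\ref{upper}. Suppose that the first lower bound fails along a sequence $(n_i,\theta_i,v_i)$. A limit of the corresponding time averages is a stationary measure on the projective bundle of $V$ with mean expansion less than $L_1$. Some ergodic component has the same property, and it projects to the Haar measure. By Birkhoff's theorem, the vectors that are typical for this component lie in the equator of $V$. But this equator vanishes by Proposition~\ref{tensor}(3).

The second limit is the first one for the law of $(-\alpha,A_V(\cdot-\alpha)^*)$. This law is ergodic and has the same exponents. Its invariant subbundles are the orthogonal complements of those of $A_V$, so the same argument applies.
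\end{proof}

\section{Mixed random-quasiperiodic cocycles}\label{mixed}

We add a fifth condition to those of Theorem~\ref{main}:
\begin{enumerate}
\item[(e)] \emph{For every gap $k$, the law $\wedge^k\nu$ has a leading factor of multiplicity one.}
\end{enumerate}
We will prove that (e)$\,\Rightarrow\,$(a), that (e)$\,\Rightarrow\,$(c)$\,\Rightarrow\,$(b)$\,\Rightarrow\,$(d)$\,\Rightarrow\,$(e), and that (a)$\,\Rightarrow\,$(e). Whenever a gap $k$ is fixed, we replace $\nu$ by $\wedge^k\nu$ and write $\Delta:=L_1-L_2>0$. Constants may now depend on $\nu$.

\subsection{Multiplicity one implies continuity}\label{sufficient}

Assume (e). Each $\Sigma_k$ is upper semicontinuous, and $\Sigma_0=0$ and $\Sigma_m$ are continuous. The sequence $k\mapsto\Sigma_k$ is always concave, and for $\nu$ it is affine between consecutive gaps. It therefore suffices to prove lower semicontinuity at a gap.

Let $V=V_2/V_1$ be a leading factor with $b=1$. Let $P_1(\theta),P_2(\theta),P_3(\theta)$ be the orthogonal projections onto $V_1$, $V_2\cap V_1^\perp$ and $V_2^\perp$. For any $(\alpha,A)\in\Gcal$ put
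$$A_{il}(\theta):=P_i(\theta+\alpha)A(\theta)P_l(\theta),\qquad A^\circ:=A_{11}+A_{22}+A_{33}.$$
For elements of $\Gamma$ the blocks with $i>l$ vanish, and $A_{22}$ is the map induced on $V$. Moreover $\norm{\wedge^2A^\circ}\le\norm{\wedge^2A}$, because $\wedge^2A^\circ$ is then a block diagonal part of $\wedge^2A$.

Fix $0<\kappa<\Delta/4$. By Proposition~\ref{uniform growth}, and by Lemma~\ref{upper} for $\nu$ and for its adjoint, there is $n$ with the following property. If $(\alpha,A)$ has law $\nu^{*n}$, then for all $\theta$ and all unit vectors $v$ in the range of $P_2(\theta)$,
\begin{equation}\label{finite scale}
\EE\log\norm{A^\circ(\theta)v}>n(L_1-\kappa),\qquad\EE\log\norm{\wedge^2A^\circ(\theta)}<n(L_1+L_2+\kappa),
\end{equation}
and the same holds with $A^\circ(\theta-\alpha)^*$ in place of $A^\circ(\theta)$.

Let $\ep>0$ and let $\tilde\nu$ be sufficiently close to $\nu$. By compactness, \eqref{finite scale} and its adjoint version persist for $\tilde\nu^{*n}$. On the support of this law the blocks with $i>l$ have norm at most $\ep^3$. Put $R:=\sum_i\ep^{-i}P_i$ and
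$$B(\theta):=R(\theta+\alpha)A(\theta)R(\theta)^{-1}=\sum_{i,l}\ep^{\,l-i}A_{il}(\theta).$$
Then $B$ has the same exponents as $A$, and $\norm{B-A^\circ}\le C_n\ep$.

Let $Z_i$ be the stationary random walk on $\T^d$ driven by $\tilde\nu^{*n}$. Choose measurable orthonormal frames in which the range of $P_2$ is a fixed subspace $F$. Then $A^\circ$ and $B$ define a Markov pair of cocycles. Since translations preserve the Haar measure, \emph{each} of $Z_0$ and $Z_1$ is independent of the group element that leads from one to the other. So~\eqref{finite scale} and its adjoint version give~\eqref{D}, with $\gamma=n\Delta/4$. By Theorem~\ref{abstract} and~\eqref{finite scale},
$$nL_1(\tilde\nu)=L_1(B)\ge L_1(A^\circ)-C\ep^\beta\ge n(L_1(\nu)-\kappa)-C\ep^\beta ,$$
where $C$ and $\beta$ do not depend on $\ep$. Letting $\ep\to0$ and then $\kappa\to0$ proves (a).

For the H\"older estimate in Theorem~\ref{main}, fix $\kappa$ and $n$, and use the given coupling with $\ep=\delta^{1/3}$. Form $A^\circ$ from the unperturbed product and $B$ from the perturbed one. Then $\norm{B-A^\circ}\le C_n\ep$ and $L_1(A^\circ)=nL_1(\nu)$, so Theorem~\ref{abstract} gives the claim. \qed

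\subsection{Large deviations and the equator}

We will use a standard fact; compare~\cite{BG}. Put $\Pi(Y):=Y^*Y/\norm Y^2$. If $\norm{A^{\pm1}}\le\Lambda$, then
\begin{equation}\label{cauchy}
\norm{\Pi(AY)-\Pi(Y)}\le C_\Lambda\,s_2(Y)/s_1(Y).
\end{equation}
Indeed, $\Pi(Y)$ is within $(s_2/s_1)^2$ of the projection onto a most expanded unit vector $u(Y)$. Also, a unit vector $v\perp u(Y)$ satisfies $|\langle v,u(AY)\rangle|\le\norm{AYv}/\norm{AY}\le\Lambda^2s_2(Y)/s_1(Y)$.

\begin{proof}[Proof that \textup{(e)$\,\Rightarrow\,$(c)$\,\Rightarrow\,$(b)}]
Lemma~\ref{upper} bounds the upper deviations of $\log\norm{\wedge^kA^n(\theta)}$ for all $k$. At a gap, the lower deviations are bounded by Proposition~\ref{uniform growth} and Azuma's inequality, applied in long blocks to the growth of one vector of the leading factor. For $k=m$, apply Lemma~\ref{upper} to $-\log|\det|$. The other values of $k$ follow from the concavity of $k\mapsto\log\norm{\wedge^kA^n(\theta)}$. This proves (c), and (b) follows by the Borel--Cantelli lemma.
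\end{proof}

\begin{proof}[Proof that \textup{(b)$\,\Rightarrow\,$(d)}]
Fix a gap and $\delta>0$. The sets
$$\big\{\theta\colon\Pp\{\norm{A^n(\theta)}\ge e^{n(L_1-\Delta/8)}\text{ for all }n\ge N\}\ge1-\delta\big\},\qquad N\ge1,$$
are closed and cover $\T^d$. By Baire's theorem one of them has nonempty interior. With probability at least $1-\delta$, the random walk enters this interior within a time that is bounded independently of the starting point. Use the Markov property at that time, and Lemma~\ref{upper} for $\wedge^2A^n$. We find $N'$ such that for all $\theta$,
$$\Pp\big\{s_2(A^n(\theta))\le e^{-n\Delta/2}s_1(A^n(\theta))\text{ for all }n\ge N'\big\}\ge1-3\delta .$$

As $\delta$ is arbitrary, \eqref{cauchy} shows that $\Pi(A^n(\theta))$ converges almost surely, and that its expectation converges uniformly in $\theta$. The limit $\Pi_\theta$ of the expectations is therefore continuous. Its kernel consists of the vectors $v$ with $\norm{A^n(\theta)v}/\norm{A^n(\theta)}\to0$ almost surely. By the Oseledets theorem this is $E_\theta$ for a.e.\ $\theta$.

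The cocycle maps these kernels into one another. So the closed set where $\dim\ker\Pi_\theta$ is maximal is forward invariant under $\supp\mu$, and must be all of $\T^d$. Hence $\ker\Pi_\theta$ is a continuous subbundle.
\end{proof}

\begin{proof}[Proof that \textup{(d)$\,\Rightarrow\,$(e)}]
Fix a gap. The continuous version of the equator $E$ is $\Gamma$-invariant. Choose a maximal flag containing $E$, and let $E^+$ be the next member. Then $V=E^+/E$ is the leading factor, since otherwise all exponents of $E^+$ would be less than $L_1$, forcing $E^+\subset E$.

Suppose that $b\ge2$. By~\eqref{sums} we have $L_1''>L_2''$, so for a.e.\ $\theta$ the cocycle $A''$ has almost surely a slow Oseledets hyperplane $H_\theta\ne0$. By Proposition~\ref{tensor}(2), this hyperplane is unchanged by finite permutations of $g_1,g_2,\ldots$. By the Hewitt--Savage law it is not random. The preimage of $\C^a\otimes H_\theta$ in $E^+$ is then an invariant subbundle, strictly larger than $E$, whose exponents are at most $L_2$. This contradicts the definition of $E$.
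\end{proof}

\subsection{Higher multiplicity implies discontinuity}

Suppose that (e) fails. Fix a gap with a leading factor $V$ of multiplicity $b\ge2$. We construct ergodic laws arbitrarily close to $\nu$ whose top exponent is smaller than $L_1$ by a fixed amount. As in~\cite{Furman}, the idea is to make typical orbits copy an exceptional one. Proposition~\ref{tensor}(2) allows us to copy a whole tube of random orbits at once. Only the frequencies and the argument of the fiber maps will be changed, so the construction is compatible with the passage to $\wedge^k\nu$.

The constants $\sigma,\gamma_0\in(0,1)$ below depend only on $\nu$. We then take $\kappa>0$ small compared with $\sigma\gamma_0$, and $\ep>0$ small in terms of $\kappa$. Choose $g_i=(\alpha_i,A_i)\in\supp\nu$, $1\le i\le r$, with repetitions allowed, such that $\nu_0:=\frac1r\sum_i\delta_{g_i}$ is very close to $\nu$. We may assume that Lemma~\ref{upper} applies to $\nu_0$ for the norms of $A$, of its factors, of $A'$ and of $\wedge^2A''$.

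For $z\in\Z^r$ write $z\cdot\alpha=\sum z_i\alpha_i$, $|z|=\sum|z_i|$ and $g^z=g_1^{z_1}\cdots g_r^{z_r}$. We may also assume that $\{z\cdot\alpha\colon z\in\mathcal Z\}$ is $\ep$-dense in $\T^d$ for some finite set $\mathcal Z\subset\Z^r$. Put $\mathbf e:=(1,\ldots,1)$ and $w:=g^{\mathbf e}$.

\begin{lemma}\label{no gap}
There are arbitrarily large integers $q$ for which some $\theta_0\in\T^d$ satisfies
$$s_1(A''_{w^q}(\theta_0))\le e^{\kappa q}\,s_2(A''_{w^q}(\theta_0)).$$
\end{lemma}

\begin{proof}
Otherwise, by~\eqref{cauchy}, $\Pi(A''_{w^q}(\theta))$ converges uniformly to a projection of rank one. Its kernel
$$H_\theta=\{v\colon\norm{A''_{w^q}(\theta)v}/\norm{A''_{w^q}(\theta)}\to0\}$$
is a continuous field of hyperplanes. For $g\in\Gamma$, the elements $gw^q$ and $w^qg$ have the same frequency, so this field is $\Gamma$-invariant by Proposition~\ref{tensor}(2). Then $\C^a\otimes H_\theta$ is a nontrivial continuous invariant subbundle of the factor $V$, which is impossible.
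\end{proof}

Take such a $q$, very large, and put $N:=qr$. From now on products are drawn with law $\nu_0$, and $o(1)$ refers to $q\to\infty$. Let $S_i\in\Z^r$ count the occurrences of each index in the first $i$ steps. With probability $1-o(1)$,
\begin{equation}\label{tube}
\max_{i\le N}\,|S_i-(i/r)\,\mathbf e|\le N^{3/5}.
\end{equation}

\begin{lemma}\label{deficient}
There are $\sigma,\gamma_0\in(0,1)$, depending only on $\nu$, such that uniformly in $|z|\le\sigma N$,
$$\Pp\big\{\norm{A^N(\theta_0+z\cdot\alpha)}\le e^{N(L_1-2\gamma_0)}\big\}=1-o(1).$$
\end{lemma}

\begin{proof}
Let $g$ be the random product of length $N$. Put $\theta=\theta_0+z\cdot\alpha$ and $z'=z+S_N-q\mathbf e$. On the event~\eqref{tube} we have $|z'|\le2\sigma N$. The elements $g\,g^z$ and $g^{z'}w^q$ have the same frequency. By Proposition~\ref{tensor}(2) and Lemma~\ref{no gap},
$$s_1(A''_g(\theta))\le e^{(\kappa+C\sigma)N}s_2(A''_g(\theta)).$$
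Combine this with the upper bounds for $\norm{A'_g}$ and $\norm{\wedge^2A''_g}$ from Lemma~\ref{upper}, and with~\eqref{sums}. If $\sigma$ and $\kappa$ are small, then with probability $1-o(1)$,
\begin{equation}\label{V small}
\frac1N\log\norm{A_V^N(\theta)}\le\frac{L_1+L_2}2+3\kappa+C\sigma\le L_1-\frac\Delta4 .
\end{equation}

Now expand the block triangular product $A^N(\theta)$ according to the flag. There are polynomially many terms in $N$. Each is a product of iterates of distinct factors over disjoint time intervals, separated by a bounded number of off-diagonal blocks. By Lemma~\ref{upper}, with probability $1-o(1)$, on every interval of length at least $\sqrt N$ each factor grows at a rate at most $\kappa$ above its top exponent.

Consider a term that spends time $(1-x)N$ in $V$. Its growth rate is at most $L_1-x\Delta+2\kappa$. By~\eqref{V small} and invertibility, it is also at most $L_1-\Delta/4+Cx+\kappa$. It suffices to take $\gamma_0$ with $3\gamma_0\le\min_{0\le x\le1}\max\{x\Delta,\ \Delta/4-Cx\}$.
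\end{proof}

\begin{proof}[Proof that \textup{(a)$\,\Rightarrow\,$(e)}]
Consider the tube
$$\Pcal:=\{z\in\Z^r\colon0\le z_r<2q,\ \ 0\le z_i-z_r<q^{2/3}\text{ for }i<r\}.$$
It is a box with respect to a basis of $\Z^r$. Choose $\tilde\alpha_1,\ldots,\tilde\alpha_r$ whose coordinates, together with $1$, are rationally independent. Take them so close to the $\alpha_i$ that $|\tilde\alpha_i-\alpha_i|<\ep$ and $|z\cdot(\tilde\alpha-\alpha)|<\ep$ on $\Pcal$.

These frequencies generate a free action of $\Z^r$. By the Rokhlin lemma for such actions~\cite{KW}, there is a Borel set $U$ whose translates $U+z\cdot\tilde\alpha$, $z\in\Pcal$, are disjoint and have total measure at least $1/2$. For $u\in U$ choose measurably $z(u)\in\mathcal Z$ such that $\theta_0+z(u)\cdot\alpha$ is $\ep$-close to $u$. Define
$$\varphi(u+z\cdot\tilde\alpha):=\theta_0+(z(u)+z)\cdot\alpha\qquad(u\in U,\ z\in\Pcal),$$
and let $\varphi$ be the identity off the tower. Then $\varphi$ is $2\ep$-close to the identity. Let $\tilde A^n$ be the random products generated by the elements $(\tilde\alpha_i,A_i\circ\varphi)$, taken with equal weights.

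The fiber maps in $\supp\nu$ are equicontinuous. So for small $\ep$ the first bound of Lemma~\ref{upper} gives $\sup_\theta\EE\log\norm{\tilde A^{n_1}(\theta)}\le n_1(L_1+\kappa)$. By subadditivity,
\begin{equation}\label{everywhere}
\frac1N\EE\log\norm{\tilde A^N(\theta)}\le L_1+2\kappa\qquad\text{for all }\theta .
\end{equation}

Now let $\theta=u+z\cdot\tilde\alpha$, where $u\in U$, $0\le z_r\le\sigma q/2$ and $N^{3/5}<z_i-z_r<q^{2/3}-N^{3/5}$ for $i<r$. For large $q$ these points fill a set of measure at least $\sigma/10$, and they satisfy $|z(u)+z|\le\sigma N$. On the event~\eqref{tube} the path $z+S_i$ stays in $\Pcal$, so that $\tilde A^N(\theta)=A^N(\varphi(\theta))$. By Lemma~\ref{deficient}, the left side of~\eqref{everywhere} is at most $L_1-\gamma_0$ at these points. Hence
$$\frac1N\int\EE\log\norm{\tilde A^N(\theta)}\,d\theta\le L_1+2\kappa-\frac{\sigma\gamma_0}{10}<L_1-\frac{\sigma\gamma_0}{20}.$$

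By Lusin's theorem we may replace $\varphi$ by a continuous map, still $2\ep$-close to the identity, without losing the strict inequality. We obtain an ergodic law $\tilde\nu\in\Prob_c(\Gcal)$, as close to $\nu$ as we like, with $L_1(\tilde\nu)<L_1(\nu)-\sigma\gamma_0/20$. Thus (a) fails, and Theorem~\ref{main} is proved.
\end{proof}

\subsection{Mixing frequencies and nonlinear perturbations}

\begin{proof}[Proof of Theorem~\ref{mixing thm}]
Assume (i). Let $E$ be the equator of an exterior power of $\mu\times\pi$, and let $P(\theta)$ be the orthogonal projection onto $E_\theta$. In the relation $A(\theta)E_\theta=E_{\theta+\alpha}$, the left side is independent of $\alpha$. Hence $P(\cdot+\alpha)=\Qop P$ in $L^2$ for $\mu$-a.e.\ $\alpha$. Comparing Fourier coefficients gives $\norm{\hat P(l)}=|\hat\mu(l)|\,\norm{\hat P(l)}$. So $P$ is constant and (d) holds. This proves (ii), which clearly implies (iii).

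If (i) fails, there is $l\ne0$ such that $\langle l,\alpha\rangle$ takes $\mu$-a.s.\ a single value $\omega\in\T$. By ergodicity $\omega$ is irrational. For $G\in C^0(\T,\SL_2(\R))$ and $A(\theta)=G(\langle l,\theta\rangle)$, the exponent $L_1(\mu\times\delta_A)$ equals that of the deterministic cocycle $(\omega,G)$.

Take $G(x)$ to be $\operatorname{diag}(2,1/2)$ followed by the rotation of angle $2\pi x$. This cocycle has positive exponent by~\cite{Herman}. It is not uniformly hyperbolic, because it is not homotopic to a constant. By~\cite{Bochi,BochiViana}, the exponent over the fixed rotation $\omega$ is discontinuous at every such cocycle. Thus (iii) fails.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{nonlinear}]
Regard $\pi$ as a mixed cocycle over a point, that is, take $d=0$. Then $\Gamma_0=\Gamma$, so every leading factor has multiplicity one, and the projections $P_i$ of Section~\ref{sufficient} are constant.

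Let $x$ be distributed according to the invariant measure. Each of $x$ and $f_n\cdots f_1x$ is independent of the first $n$ triples. This is the only property of the base used in the last paragraph of Section~\ref{sufficient}. Hence at each gap $\Sigma_k$ changes by at most $C\delta^\beta$, with constants that depend only on $\pi$. The same is clear for $k=m$.

Concavity in $k$ gives the lower bound for the remaining $\Sigma_k$. The upper bound follows from subadditivity, by comparing the two products at one fixed large time. For toral automorphisms, take $B_i=Df_i$.
\end{proof}

\end{document}
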